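# Polynomially Many Local Moves for Every Knot Type

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every knot type $K$ we show that there is a polynomial $p_K$ such that any two edge-ideal triangulations of $K$ with at most $n$ tetrahedra are related by at most $p_K(n)$ local moves. We prove the corresponding bound on Pachner moves for every compact orientable irreducible 3-manifold whose boundary is a (possibly empty) union of tori, apart from the closed geometric manifolds. This includes all non-split link exteriors. The published bound for knot exteriors is a tower of exponentials. Our main tool uses polynomially many moves to turn a normal surface of small genus, but possibly exponential weight, into a subcomplex.

## 1 Introduction

Software for 3-manifolds simplifies triangulations by local moves. Experiments suggest that few moves are usually needed [Bur11], although hard instances can be manufactured [HL26]. The proven bounds are of a different order. For the 3-sphere, Mijatović [Mij03] and King [Kin04] give $2^{O(n^2)}$ moves for $n$ tetrahedra. For knot exteriors, Mijatović [Mij05] gives a tower of exponentials of exponential height. Better bounds are known for geometric triangulations, in terms of their geometry [KP19, KR20]. Lackenby [Lac26] recently proved a polynomial bound on Reidemeister moves for each link type, but his argument relies on the link being given by a diagram.

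He, Sedgwick and Spreer [HSS25] represent a knot by an **edge-ideal triangulation** $(\mathcal T,\ell)$, that is, a triangulation of $\mathbb S^3$ with the knot as a loop $\ell$ of edges. They factorise the knot by crushing normal spheres. Crushing is a global operation, and, as they point out, its theory is largely confined to spheres and discs. We show that local moves can do this work at polynomial cost, for surfaces of any genus. This lets us simplify the whole triangulation.

An **edge-ideal move** is either a Pachner move that removes no edge of $\ell$, or an isotopy of $\ell$ across one triangle that exchanges one of its edges for the other two.

**Theorem 1.** *For every knot type $K$ there is a polynomial $p_K$ such that any two edge-ideal triangulations of $K$ with at most $n$ tetrahedra are related by at most $p_K(n)$ edge-ideal moves.*

**Theorem 2.** *Let $M$ be a compact orientable irreducible 3-manifold whose boundary is a (possibly empty) union of tori, and suppose that $M$ is not a closed geometric manifold. There is a polynomial $p_M$ such that any two triangulations of $M$ with at most $n$ tetrahedra are related by at most $p_M(n)$ Pachner moves.*

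Theorem 2 also holds for ideal triangulations, if material vertices are allowed along the way. Both theorems rest on a statement in which the polynomial is universal. The terminology is explained in Section 2.

**Theorem 3.** *There is a polynomial $p$ with the following property. Let $(N,P)$ be a simple 3-manifold with boundary pattern, triangulated with $n$ tetrahedra. Let $S$ be an essential surface, and put $s=b_0(S)+b_1(S)+|S\cap P|$. Then at most $p(n+s)$ Pachner moves make a surface isotopic to $S$ into a subcomplex.*

The degrees of $p_K$ and $p_M$ depend on $K$ and $M$. We prove that short sequences of moves exist, and give no efficient way to find them.

The proof has three parts. Section 4 coarsens the cell structure on a normal surface in polynomially many rounds, treating almost all parallel sheets alike. The only obstruction is a long spiral, and we show that a long spiral forces a torus or annulus summand. Section 5 applies this to crushing, and simplifies balls. Section 6 works down a hierarchy. The difficulty there is that a surface can be small in the triangulation and still carry a highly twisted marking. We rule this out using auxiliary surfaces in finite covers. Section 7 assembles the pieces, and Section 3 provides the bookkeeping used throughout.

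Several ideas come from earlier work. The plan of shrinking the surfaces of a hierarchy one at a time, with torus and annulus summands as the obstruction, is Lackenby's [Lac15, Lac26]. The coarsening adapts Jeż's recompression [Jez16] and tree contraction [MR85]. The bound on spirals is analogous to a bound of Diekert and Robson for quadratic word equations [DR99]. Section 5 makes Matveev's simplification of spines [Mat07] quantitative. The control of markings has a precedent, for products, in work of Lackenby and Purcell [LP24].

## 2 Background

All 3-manifolds are compact, orientable and piecewise linear. We write $\operatorname{poly}(x)$ for a quantity bounded by a polynomial in $x$. When a manifold has been fixed, polynomials and the word "bounded" may depend on it.

### 2.1 Triangulations and moves

A triangulation $\mathcal T$ consists of $|\mathcal T|$ tetrahedra with faces glued in pairs. Its barycentric subdivision is $\mathcal T'$. The **Pachner moves** are the 1-4 and 2-3 moves and their inverses. If there is boundary, we also allow attaching a tetrahedron along one, two or three boundary triangles, and the inverse. These become ordinary Pachner moves once each boundary component is coned to an ideal vertex. The barycentric subdivision of an ideal triangulation has this coned form.

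Stellar subdivision of a simplex surrounded by distinct tetrahedra is a composition of Pachner moves. For an edge, use one 1-4 move, then 2-3 moves around the edge, then one 3-2 move. For an edge of $\ell$, reroute $\ell$ through the new vertex after the 1-4 move. Hence $\mathcal T'$ is $O(|\mathcal T|)$ moves from $\mathcal T$.

Two simplicial triangulations of a manifold that agree on a subpolyhedron are related by stellar subdivisions, and their inverses, that leave the subpolyhedron alone [TV92, Theorem 3.2.B]. So a change between finitely many fixed triangulations takes boundedly many moves. We refer to this as **finiteness**.

### 2.2 Boundary patterns and normal surfaces

A **pattern** $P$ in $\partial N$ is a disjoint union of circles and trivalent graphs. It cuts $\partial N$ into **faces**. A surface is **clean** if it misses $P$. A clean annulus is **inessential** if it is parallel to an annulus in $\partial N$ that meets $P$ only in core curves, if at all.

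A two-sided surface is **essential** if:

- it is incompressible;
- every clean boundary-compressing disc meets it in an arc that cuts off a clean disc; and
- no component is a sphere, a clean disc, an inessential annulus, a boundary-parallel torus, or a boundary-parallel disc meeting $P$ twice.

The pair $(N,P)$ is **simple** if $N$ is irreducible, the faces are incompressible, every incompressible clean annulus is inessential, and every incompressible torus is parallel to a clean boundary component.

**Theorem 4** ([Mat07, 3.3.25, 4.1.36, 6.3.20, 6.3.21]; see [Lac26, Section 2])**.** *Let $N$ be irreducible with incompressible faces, and let $P$ be a subcomplex of a simplicial triangulation. Every essential surface $S$ is isotopic, preserving $P$, to a normal surface. Suppose that $S$ has least weight in its class and is a sum of two non-empty normal surfaces. Then the summands can be chosen within their isotopy classes so that their components are incompressible, and none is a sphere, a projective plane, a clean disc, an inessential annulus, or a torus parallel to a clean boundary component.*

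Call a normal surface $S$ **lean** if there is no connected clean normal surface $Y$ with $\chi(Y)\geqslant0$ and $3Y\leqslant S$ in every normal coordinate. This definition, Lemma 5(a) and Section 4 apply unchanged when one type of octagon is allowed.

**Lemma 5.**

(a) *A lean surface in an $n$-tetrahedron triangulation has weight at most $2^{O(n)}(n+s)$, where $s=b_0(S)+b_1(S)+|S\cap P|$.*

(b) *If $(N,P)$ is simple, then every least-weight essential surface is lean.*

*Proof.* (a) Write $S=\sum\lambda_iV_i$, with $O(n)$ vertex surfaces $V_i$ and real $\lambda_i\geqslant0$. Each $V_i$ is connected and has coordinates at most $2^{O(n)}$ [HLP99]. Consider the linear function $f(V)=2|V\cap P|-\chi(V)$. If $V_i$ is clean with $\chi(V_i)\geqslant 0$, then $\lambda_i<3$ and $f(V_i)\geqslant-2$. Otherwise $f(V_i)\geqslant1$. Hence $\sum\lambda_i=O(n+s)$.

(b) If $3Y\leqslant S$, apply Theorem 4 to $S=(S-2Y)+2Y$. The components of $2Y$ are clean spheres, discs, annuli or tori, and all of these are excluded. ∎

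### 2.3 Virtual retractions and conjugators

A subgroup is a **virtual retract** if it is a retract of a finite-index subgroup containing it. The following combines work of Thurston, Bonahon, Haglund and Wise, Wise, and Chesebro, DeBlois and Wilton [HW08, Wis21, CDW12]; see [AFW15].

**Theorem 6.**

(a) *Let $N$ be irreducible, with non-empty incompressible boundary and no incompressible torus. Then $\pi_1N$ is torsion-free hyperbolic, and its finitely generated subgroups are virtual retracts.*

(b) *In a finite-volume hyperbolic 3-manifold group, geometrically finite subgroups are virtual retracts. A connected non-separating essential surface is either a fibre or geometrically finite.*

We also use two facts about a pseudo-Anosov element $\varphi$ of a fixed mapping class group. Its centraliser is a finite extension of $\langle\varphi\rangle$. If $\psi$ is conjugate to $\varphi$, then some conjugator has word length $O(|\varphi|+|\psi|)$ [MM00, Theorem 7.2].

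## 3 Cell structures

In this section we replace Pachner moves by a more flexible operation of comparable cost.

### 3.1 Steps

A **cell structure** on a surface or 3-manifold is a decomposition obtained by gluing polygons or polyhedra. We allow monogons, bigons and self-identifications, and a closed cell always means the ball before gluing. The **size** $|K|$ is the number of top-dimensional simplices in the barycentric subdivision $K'$. A pattern or ideal loop, if present, must be a subcomplex, and we work up to isotopies preserving it.

A subdivision $K$ of $L$ is **shelled** if, for each 3-cell $C$ of $L$, the 3-cells of $K$ in $C$ are embedded in $C$ and can be ordered so that each meets the union of its predecessors in a disc. Cells of lower dimension may be subdivided arbitrarily. A **step** passes from $L$ to $K$ or back, and costs $|K|$. An **equivalence** is a sequence of steps, and its cost is the sum of their costs. An equivalence of $(N,P)$ restricts to an equivalence of each face.

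The **handle structure** $H(\mathcal T)$ has one 3-cell for each simplex of $\mathcal T$, namely the star of its barycentre in $\mathcal T''$. We add $P$ to its 1-skeleton.

**Lemma 7.** *If $K$ and $L$ are equivalent at cost $c$, then $K'$ and $L'$ are related by $\operatorname{poly}(c)$ Pachner moves, or edge-ideal moves if there is an ideal loop. Conversely, a Pachner move is a pair of steps. The structures $K$ and $K'$ are equivalent at linear cost, as are $\mathcal T$ and $H(\mathcal T)$.*

*Proof.* Let $K$ be a shelled subdivision of $L$, and cone off the boundary. Subdivide the 2-skeleton of $K$ barycentrically twice and cone each 3-cell of $K$. Call the result $\mathcal T_0$.

A shellable simplicial ball with $k$ tetrahedra can be replaced by the cone on its boundary using $k$ Pachner moves [Lic99, Lemma 5.7]. Two cones on spheres, glued along a disc, form a shellable ball: shell the first cone, and then shell the second starting with the common disc. So we can merge the cones inside each 3-cell of $L$. The two cones over a 2-cell of $L$ form the suspension of a disc, which is also shellable. So we can retriangulate each 2-cell as a cone. Finally, remove the surplus vertices on each edge by inverse stellar subdivisions. This gives $L'$. The same procedure with $L=K$ gives $K'$.

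A Pachner move erases the interior of a ball and subdivides it again. Finally, $\mathcal T_0$ is a shelled subdivision of both $K$ and $K'$, and $\mathcal T''$ is a shelled subdivision of both $\mathcal T$ and $H(\mathcal T)$. ∎

Call $(N,P)$ **simplifiable** if every cell structure $K$ on it is equivalent, at cost $\operatorname{poly}(|K|)$, to one of bounded size. By Lemma 7 and finiteness, Theorem 2 amounts to saying that $M$, with empty pattern, is simplifiable.

### 3.2 Collars and layers

We often use the following **product rule**. Suppose that a 3-cell is a product $D\times I$, or that we are given a collar of a subsurface of its boundary. Then the product of $I$ with a cell structure on the base can be inserted or erased at polynomial cost. To see this, refine the base to a shellable triangulation in the first case, or to a handle decomposition in the second, and add the prisms over its cells in order. This gives a shelled subdivision of both structures. If the two ends of $D\times I$ carry different further subdivisions, first cut it into two layers.

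A two-sided subcomplex $\Sigma$ is **collared** if, on one side, it has a neighbourhood $\Sigma\times[0,1)$ that every cell meets in a union of products. For example, $\partial N$ is collared in $H(\mathcal T)$. A **layered product** over $\Sigma$ is a stack of products $\nu_i\times I$, where the $\nu_i$ are cell structures on $\Sigma$ and, of any two consecutive ones, one subdivides the other.

**Lemma 8.** *Let $\Sigma$ be a collared surface in $K$.*

(a) *If the structure on $\Sigma$ is equivalent to $\nu$ at cost $c$, then at cost $\operatorname{poly}(|K|+c)$ we obtain a collared copy of $\Sigma$ with structure $\nu$. If $\Sigma=\partial N$, this copy can be taken to be the boundary itself.*

(b) *Cut $N$ along $\Sigma$, and add the boundaries of the two copies $\Sigma_\pm$ to the pattern. An equivalence of the cut manifold of cost $c$ can be carried out in $N$ at cost $\operatorname{poly}(|K|+c)$. It leaves a layered product between $\Sigma_-$ and $\Sigma_+$.*

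*Proof.* Insert a product $\Sigma\times I$. Cutting a layer in two is a step, and the product rule changes the walls of a layer. For (a), do this in the middle (or outermost) layer once for each step of the given equivalence. For (b), before each step, split off a new layer next to $\Sigma_\pm$ and give it the walls that the step will produce. The step is then a step in $N$. ∎

**Lemma 9.** *Fix a surface $\Sigma$.*

(a) *Fix a cell structure $\nu$ on $\Sigma$. If $\nu$ and $g(\nu)$ are equivalent at cost $c$, then the mapping class $g$ has word length $\operatorname{poly}(c)$. Conversely, a word of length $c$ gives an equivalence of cost $O(c)$.*

(b) *Consider a layered product of size $c$ over $\Sigma$ whose ends have bounded size. It is equivalent to one of bounded size, at cost $\operatorname{poly}(c)$ and without changing its ends, in each of these cases:*

- *all layers subdivide one bounded structure;*
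- *$\Sigma$ is an annulus;*
- *$\Sigma$ is a torus, and some homeomorphism takes the pair of ends into a fixed finite set.*

*Proof.* A **spine** of a cell structure is a subgraph that contains $\partial\Sigma$, has no vertex of valence one, and has a single disc as complement. It arises from a spanning tree of the dual graph, by deleting the edges crossed by the tree and pruning. Any two spanning trees are related by linearly many exchanges of single edges. After suppressing vertices of valence two, the union of the spines before and after an exchange has bounded size.

A spine of a structure is also a spine of every subdivision. So an equivalence yields a polynomially long sequence of spines in which consecutive terms have bounded union. This proves the first claim of (a), and the converse follows from finiteness.

In the first case of (b), erase the surplus walls and then the levels. In the other cases, use the product rule to replace the layers by the sequence of spines and their consecutive unions. The product becomes a stack of polynomially many pieces from a finite list.

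For an annulus the mapping class group is finite, since isotopies may move the boundary. So by finiteness any two adjacent pieces can be replaced by a single piece from a fixed finite list. For a torus, the stack spells a word representing a bounded element of the virtually free group $GL_2(\mathbb Z)$. If this word is long, it has a non-geodesic subword of bounded length, which we shorten using finiteness. ∎

## 4 Turning a normal surface into a subcomplex

In this section we prove the following. With Lemmas 5(b) and 7, it implies Theorem 3.

**Theorem 10.** *Let $\mathcal T$ be an $n$-tetrahedron triangulation of $(N,P)$, let $S$ be a two-sided lean normal surface, and put $s=b_0(S)+b_1(S)+|S\cap P|$. Then $\mathcal T$ is equivalent, at cost $\operatorname{poly}(n+s)$, to a cell structure in which $S$ is a collared subcomplex.*

Throughout this section, "polynomial" means polynomial in $n+s$.

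### 4.1 Colours and columns

The surface $S$ cuts the handles of $H(\mathcal T)$ into **chunks**. It inherits a trivalent cell structure $\Gamma$ with three kinds of polygon: **vertex discs** in the handles of edges, **bands** in the handles of triangles, and **elementary discs** in the handles of tetrahedra. Each polygon has $O(n)$ sides. A **prism** is a chunk between two parallel polygons. The other chunks have total size $O(n)$.

**Lemma 11.** *The polygons can be coloured $V$, $W$ or neutral so that:*

(i) *vertex discs are $V$, elementary discs are $W$, and no $W$ polygon meets $\partial S$;*

(ii) *each component of the union of the $V$ polygons, or of the $W$ polygons, is a disc made from a tree of polygons;*

(iii) *only polynomially many polygons are neutral, and only polynomially many prisms have ends of different colours.*

*Proof.* Order the normal arcs of $S$ by parallel family, with boundary families first, and within a family by position. Let $\Phi$ be the greedy spanning forest of the graph of normal arcs: an arc lies in $\Phi$ unless smaller arcs already join its endpoints. Colour the bands of $\Phi$ with $V$. Each circle of $\partial S$ has one band outside $\Phi$, which we make neutral. The remaining bands form a graph on the elementary discs with at most $b_1(S)$ independent cycles. Make one band neutral for each cycle, and colour the rest $W$.

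It remains to count the pairs of consecutive parallel arcs with exactly one member in $\Phi$. Let $G$ be the graph whose vertices and edges are the gaps between consecutive parallel vertices and arcs. Take two copies of the graph of normal arcs, one for each side of $S$. The ends of the gaps form a subgraph $\tilde G$ of these copies, which double covers $G$ with deck involution $\theta$. Only $O(n)$ edges lie outside $\tilde G$.

The restriction of $\Phi$ to $\tilde G$ is contained in the greedy forest $\tilde\Phi$ of $\tilde G$. It misses only $O(n)$ edges of $\tilde\Phi$, because each of its components either spans a component of $\tilde G$ or touches an outside edge.

On each component of $\tilde G$, the order lifts an order on the edges of $G$. So $\tilde\Phi$ treats the two lifts of an edge differently only if both join the same two components $C_1,C_2$ of the preimage of the smaller edges. If $\theta C_1=C_2$, we have found a one-sided cycle of $G$ disjoint from all those found earlier. Otherwise $C_1$ and $C_2$ are $\theta$-invariant, and we are merging two components that each contain an earlier such cycle. Disjoint one-sided cycles give disjoint Möbius bands in $N$ cut along $S$. These are independent in mod 2 homology, so there are $O(n+s)$ of them. ∎

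Declare the following chunks to be **fixed**:

- all chunks that are not prisms;
- prisms that meet $P$, have a neutral end, or have ends of different colours;
- the chunks on both sides of one chosen polygon in each component of $S$.

From now on, prisms are assumed not to be fixed. A vertex or edge of $\Gamma$ is fixed if it lies on a fixed chunk. Let $m\geqslant n+s$ be a polynomial bound for the number of these.

An edge inside a coloured disc is a **chord**. The other edges form a graph $c$ that contains every vertex, and branches only on neutral polygons. Every coloured disc has a fixed vertex.

A **wall** is a vertical face of a prism that lies on no fixed chunk. Edges joined by walls form **columns**. Each column ends in fixed edges, so there are at most $m$ columns. The **label** of a directed edge of $c$, or of a chord crossed in a given direction, is its column together with that direction. A column lies over a run of parallel vertices, and beside a run of parallel polygons. This has two consequences.

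- **(S1)** Distinct edges leaving a vertex, or distinct crossings leaving a polygon, have distinct labels.
- **(S2)** Two walks with the same sequence of labels, either along $c$ or across chords, are vertical shifts of each other. All intermediate shifts are walks with these labels too.

### 4.2 There are no long spirals

**Lemma 12.** *If a word $u^k$ labels an arc of $c$, then $k=O(m^3)$.*

*Proof.* We may assume that $u$ is primitive and $k\geqslant3$.

*Shifts and heights.* Let $w$ be a word with first letter $b$, and number the edges in the column of $b$ consecutively. Let $J(w)$ be the set of positions at which a walk labelled $wb$ starts. By (S2), this is an interval, and the map from starting position to final position is a translation or a reflection. If $w^3$ labels an embedded walk, the map is a non-zero translation, and we call its length the **shift** of $w$. Rotating or inverting $w$ preserves the shift, and changes $|J(w)|$ by at most the shift.

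Let $p$ be the shift of $u$. Since $|J(u)|>(k-2)p$, it suffices to show that $|J(u)|=O(m^3p)$.

Put $Q=100m$. The **height** of a cyclic word is the largest value of $|J|$ over its rotations. A **spiral** is a primitive cyclic word along $c$, up to inversion, with shift $p$ and height at least $Qp$.

There are at most $4m$ spirals. Indeed, the topmost walk for a spiral contains an edge $e$ at the end of a column. The edge $p$ places below $e$ is joined to $e$ by one period of the spiral, along an unbranched arc of $c$. So that end of the column determines the spiral up to a choice of direction.

*Axes.* Fix a colour. A walk along the boundary of a disc of this colour induces a walk in its dual tree, which crosses a chord whenever the first walk passes an endpoint of that chord. The labels of the first walk determine those of the second. So a spiral bordering this colour gives a cyclic word of crossings. Its cyclic reduction $\gamma$ is non-empty, since otherwise the spiral would close up after one period. We call $\gamma$ an **axis**. It has shift $p$.

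Choose one representative word for each axis, up to rotation and inversion. Number the chords $e(t)$ in its first column so that the translation is $t\mapsto t+p$. For $t\in J(\gamma)$, let $R(t)$ be the region between $e(t)$ and $e(t+p)$. It has a left and a right side, consistently in $t$, because $N$ is orientable. For a given side and a word $\lambda$, let $J_\lambda$ be the set of $t$ for which that side of $R(t)$ has label $\lambda$. This is an interval by (S2).

A spiral with axis $\gamma$ has a rotation or inverse rotation $\lambda$ that occurs as such a side. We say that the spiral is **attached** to that side of $\gamma$. Two consecutive sides labelled $\lambda$ give a walk labelled $\lambda^2$. Conversely, the middle third of a walk labelled $\lambda^3$ is a side of some $R(t)$. Hence $|J_\lambda|$ differs from the height of the spiral by at most $3p$.

The axis is primitive. For if $\gamma=\gamma_0^j$, then $R(t)$ splits into regions for $\gamma_0$ starting at $t,t+p/j,\dots$. We can choose $t$ so that all these positions lie in $J_\lambda$, and then $\lambda$ is a $j$th power. It follows that each spiral is attached exactly once for each colour that it borders. Conversely, if $\lambda$ is a proper power then so is $\gamma$. Thus every $\lambda$ with $|J_\lambda|\geqslant(Q+3)p$ is a spiral attached to $\gamma$.

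*Balance.* We claim that the heights of the spirals attached to either side of $\gamma$ add up to $|J(\gamma)|$, with error $O(m^2p)$. The intervals $J_\lambda$ partition $J(\gamma)$, so we must show that the short ones cover only $O(m^2p)$ positions.

Let $I=J(\gamma)\cap(J(\gamma)+p)$. If $t,t+p\in I$, then no chord $e(t')$ with $t'\in I$ separates $e(t)$ from $e(t+p)$. Otherwise, shifting by $p$ shows that the tree path from $e(t')$ to $e(t'\pm p)$ is labelled by a proper rotation of $\gamma$. But this path is also labelled by $\gamma$ or by a rotation of $\gamma^{-1}$. That is impossible for a primitive cyclically reduced word.

Cut the discs of our colour along the chords $e(t')$, $t'\in I$. The pieces form a forest. A leaf bounded by $e(t')$ requires $t'+p\notin I$ or $t'-p\notin I$, so there are at most $2p$ leaves. The pieces of degree at least three therefore have total degree at most $6p$. So for all but $8p$ values of $t\in J(\gamma)$, we have $t,t+p\in I$ and $R(t)$ is a single piece. Call these values **good**. Good regions have disjoint interiors.

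Let $t$ be the largest good element of some $J_\lambda$. At most $2m$ good regions contain a fixed edge. If $R(t)$ does not, then it shifts to $R(t+1)$, so $t+1$ lies in $J_\lambda$ and is not good. Then either $t+1+p\notin I$, or $R(t)$ contains in its interior one of the two chords just beyond the ends of $I$. Hence at most $2m+3$ of the intervals $J_\lambda$ contain a good element, and the claim follows.

*A summand.* Form a graph whose vertices are the axes and whose edges are the spirals. A spiral in $\partial S$ borders only one colour, so it has a free end. A walk in this graph is **legal** if it crosses each vertex from one side to the other. Replace each edge by as many strands as its height, and at each vertex match as many strands across as possible. Only $O(m^3p)$ strand ends at vertices remain unmatched.

Suppose that some height exceeds a suitable multiple of $m^3p$. Following strands, we find a legal walk that is closed or joins two free ends. We may assume that it repeats no directed edge, so it has length at most $8m$.

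Each passage through a vertex $\gamma$ specifies a left word and a right word. Take the polygons along one period of $\gamma$. Add the polygons hanging to the left that the left word visits, and likewise on the right. Gluing the two end chords gives an annulus. Gluing consecutive annuli along their common spirals gives a surface $X$ with $\chi(X)=0$.

The polygons of $X$ fit together as in a normal surface. So their numbers solve the matching equations, and determine the Euler characteristic. The surface $X$ is clean, because polygons meeting $P$ have all their edges in columns of length one. Each half of each annulus occurs at least $Q-4$ times disjointly in $S$, in the regions $R(t),R(t+p),\dots$. There are at most $16m$ halves, so $3X\leqslant S$. The embedded normal surface with the coordinates of $X$ has a clean component with $\chi\geqslant0$. This contradicts leanness. ∎

### 4.3 Coarsening the surface

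We first thin out the vertices.

**Lemma 13.** *There are sets $X_0\supseteq X_1\supseteq\dots\supseteq X_r$, with $r$ polynomial, such that $X_0$ is the set of all vertices, $X_r$ is the set of fixed vertices, and for each $k$:*

(i) *there are $O(m^3)$ points of $X_k$ between consecutive points of $X_{k+1}$ along $c$;*

(ii) *only polynomially many vertical edges of prisms have exactly one end in $X_k$.*

*Proof.* The set $X_k$ cuts $c$ into pieces. For each pair of mutually inverse words labelling pieces, choose one word as positive. This directs every piece. Delete a non-fixed vertex if both adjacent pieces point towards it, or if the two pieces have the same label when read through it. Let $X_{k+1}$ be the set that remains.

By (S1), the two pieces leaving a vertex have different labels. So under a random choice, each non-fixed vertex is deleted with probability at least $1/4$. We make a choice that deletes at least a quarter of them. By Lemma 5(a), $r$ is polynomial. A piece of $X_{k+1}$ has a label $u^av^b$, where $u$ and $v$ label pieces of $X_k$. So (i) follows from Lemma 12.

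For (ii), divide the walls over $c$ into $O(m)$ strips whose top and bottom arcs have no fixed interior vertices. The top and bottom of a strip have the same labels. Suppose that their copies of $X_k$ agree on a subarc bounded by two common points. Then the copies of $X_{k+1}$ agree on the interior of that subarc, since the rule depends only on the adjacent pieces. By induction, the top and bottom each have at most $2k+2$ points of $X_k$ outside the stretch of agreement. ∎

Gluing prisms along the walls over chords gives **slabs** $A\times I$. The dual graph of each end of a slab immerses in a tree. So both ends are subpolygons of coloured discs. Any side of an end that is a chord is fixed.

A **state** consists of a set of vertices and a non-crossing set of diagonals between them in each coloured disc. It must include the fixed vertices and fixed chords. Together with $c$, it gives a cell structure on $S$. A **defect** is a vertex or diagonal of the state, in one end of a slab, whose partner at the other end is not in the state.

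**Lemma 14.** *There is a polynomially long sequence of states from $\Gamma$ to a state of polynomial size such that:*

(i) *every state has polynomially many defects, and polynomially bounded valences and face sizes;*

(ii) *of any two consecutive states one refines the other, and each face of the coarser contains polynomially many vertices of the finer.*

*Proof.* Work in a coloured disc $D$. A polygon of $\Gamma$ is **$k$-branching** if it contains a point of $X_k$, or if at least three of its sides have points of $X_k$ behind them. Let $B_k$ be the set of vertices of the $k$-branching polygons, and $E_k$ the set of their sides that are chords. Both sets decrease with $k$. We use two elementary facts about trees.

- Each component of the union of the other polygons contains no point of $X_k$, and is bounded by at most two chords.
- Adding one point to $X_k$ creates at most three branching polygons. At most two of them contain the point, and the third is where the path from it meets the subtree spanned by the old points.

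A **shortcut of level $i$** is a diagonal joining consecutive points of $X_i$ on $\partial D$, with at least one vertex of $\Gamma$ on the open arc between them. Shortcuts do not cross. For $l\in\{k-1,k\}$, define the state $\Gamma(k,l,j)$ as follows. Its diagonals are $E_k$ and the shortcuts of level at least $j$ whose open arcs miss $B_l$. Its vertices are $X_j$ and the sets $B_l$ of all the discs. Our sequence is
$$\Gamma(0,0,0),\ \Gamma(1,0,0),\ \Gamma(1,1,0),\ \Gamma(2,1,0),\ \dots,\ \Gamma(r,r,0),\ \Gamma(r,r,1),\ \dots,\ \Gamma(r,r,r).$$
The first term is $\Gamma$, the last has polynomial size, and consecutive terms are nested. All valences are $O(r)$.

A face is a branching polygon, or lies under a shortcut, or is what remains of a non-branching component. A face under a shortcut has $O(m^3)$ vertices in $X_j$, by Lemma 13(i). A non-branching component for $X_k$ contains $O(m^3)$ points of $X_{k-1}$, and hence polynomially many points of $B_l$. Between consecutive points of $B_l$, the shortcuts leave $O(m^3)$ vertices uncovered at each level. When $j>0$ there are also the vertices of $B_r$, of which there are polynomially many. So faces have polynomial size. Property (ii) follows, using Lemma 13(i) for the last $r$ transitions.

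It remains to count defects. The chords bounding an end of a slab have fixed endpoints. So whether a polygon in that end is $k$-branching depends only on the points of $X_k$ in that end. By Lemma 13(ii) and the second fact above, the sets $E_k$ and $B_k$ at the two ends of the slabs differ in polynomially many elements altogether. A shortcut can be a defect only if its closed arc contains a vertex where some $X_i$ or $B_l$ differs between the two ends. Each vertex lies on $O(r)$ such arcs. ∎

### 4.4 Proof of Theorem 10

A state determines a cell structure on $N$. Keep the fixed chunks. In each slab, keep the vertical edges whose two ends are in the state, and insert a wall over each diagonal that is in the state at both ends. Call a face of the state **regular** if the 3-cells on both sides are non-fixed prisms over that face. An irregular face lies on a fixed chunk or on a 3-cell with a defect. So there are polynomially many irregular faces.

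Let $Z$ be a union of closed faces containing the irregular ones, and erase all open cells of $S$ outside $Z$. This merges prisms into stacks, and merges walls and vertical edges into longer ones. No stack closes up, because vertical edges lie in edges of $H(\mathcal T)$. So we obtain a cell structure. Its vertices lie in $Z$ or are vertices of $H(\mathcal T)$, and so it has polynomial size whenever $Z$ has polynomially many faces.

Enlarging $Z$ cuts stacks along horizontal discs, which is a step. Now take two consecutive states. Let $Z$ consist of the faces of the coarser state that are irregular or contain an irregular face of the finer. By Lemma 14(ii), $Z$ has polynomially many faces in both states. In each stack of the coarser structure, all sheets are subdivided in the same way by the finer state. So the finer structure is obtained by cutting 3-cells along non-crossing vertical discs, which is again a step.

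For the first state we get $H(\mathcal T)$ cut along some disjoint discs, one step from $H(\mathcal T)$. For the last state we can take $Z=S$. Then $S$ is a subcomplex, and it is collared, because at most one edge leaves each of its vertices on each side. ∎

In the final structure, the fixed chunks are unchanged apart from subdivision of their horizontal faces. The union of the prisms is divided by vertical walls.

## 5 Crushing by local moves

In this section we establish the base case for the induction in Section 6.

**Proposition 15.** *The 3-ball, with any pattern, is simplifiable.*

### 5.1 Cutting along a sphere

Given a tetrahedron $\Delta$ of $\mathcal T$, remove a small open tetrahedron from its interior and triangulate the remaining shell in a fixed way. Call the result $\mathcal T_\Delta$. For a triangulation of $\mathbb S^3$, let $\beta(\mathcal T)$ be the maximum over $\Delta$ of the number of interior Pachner moves needed to turn the ball $\mathcal T_\Delta$ into one tetrahedron. For a cell structure, put $\beta(K)=\beta(K')$.

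A Pachner move changes $\beta$ by $O(1)$. Indeed, if the move involves $\Delta$, apply finiteness to the punctured supports before and after the move. So an equivalence of cost $c$ changes $\beta$ by $\operatorname{poly}(c)$, and $\beta$ is bounded on structures of bounded size.

**Lemma 16.** *Let $Y$ be a ball subcomplex in the interior of $K$, with collared boundary $\Sigma$. Obtain $K_1$ by replacing $Y$ with one 3-cell, and $K_2$ by attaching one 3-cell to $Y$. Then $K$ is equivalent to $K_1$ at cost $\operatorname{poly}(|K|+\beta(K_2))$. If $K$ is a structure on $\mathbb S^3$, then*
$$\beta(K)\leqslant\beta(K_1)+\beta(K_2)+\operatorname{poly}(|K|).$$

*Proof.* Triangulate $\Sigma$, choose a triangle $t$, and insert $\Sigma\times I$ as two 3-cells, $t\times I$ and $(\Sigma-t)\times I$. Subdivide the second into two cones on $\Sigma-t$ with three prisms between them. This subdivision is shelled. The four prisms form the product of $I$ with the boundary of a tetrahedron.

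Subdivide barycentrically, and apply finiteness to this bounded product. We obtain $(\mathcal T_1)_{\Delta_1}\cup(\mathcal T_2)_{\Delta_2}$, where $\mathcal T_i$ is equivalent to $K_i$ at polynomial cost. Turning the second half into a tetrahedron leaves a triangulation boundedly many moves from $\mathcal T_1$. For the inequality, do this to whichever half does not contain the punctured tetrahedron. ∎

### 5.2 Block structures

A **block structure** is a cell structure on $\mathbb S^3$ with three kinds of 3-cell.

- **Caps** are disjoint embedded balls.
- **Plates** form an $I$-bundle over a compact surface $F$, divided by vertical walls. Its horizontal boundary lies on caps, and its vertical boundary on blocks.
- **Blocks** are embedded balls. A block meets other blocks in discs and meets the $I$-bundle in vertical strips. The rest of its boundary lies on caps. The discs and strips form a thickened graph, which is a theta graph, a $K_4$ or a dumbbell (two loops joined by an edge).

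We allow at most two dumbbell blocks. For example, $H(\mathcal T)$ is a block structure. Its vertices give caps, its edges give plates, its triangles give theta blocks and its tetrahedra give $K_4$ blocks.

Suppose that a theta block joins a dumbbell block to a $K_4$ block, and that the union of the three is a ball. Merge them. The graph on the new boundary has vertices $x,y,z,w$, edges $xy,xy,xz,yz,zw$, and a loop at $w$. Cut this ball along a thickened disc whose boundary crosses only the strips $xz$ and $yz$. The thickened disc is a new plate, and what remains is a theta block and a dumbbell block. We call this a **push**. It removes one $K_4$ block.

**Lemma 17.** *If a block structure $K$ has $t$ blocks of type $K_4$, then there are triangulations $\mathcal T_i$ of $\mathbb S^3$ with $\sum|\mathcal T_i|\leqslant t$ and $\beta(K)\leqslant\operatorname{poly}(|K|)+\sum\beta(\mathcal T_i)$.*

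*Proof.* For each boundary curve of $F$, take the vertical annulus over a parallel curve. Close it up to a sphere by two disjoint discs in caps, and apply Lemma 16. On each side, regard the new 3-cell as a plate. This gives block structures of total size $O(|K|)$.

In those without blocks, $F$ is closed and therefore a sphere. They reduce to bounded size by the product rule.

In the others, $F$ is a union of discs, and so the union of the blocks is connected. Merge the plates over each disc. Merge or insert theta blocks so that exactly one lies between neighbouring blocks of the other types, or keep three if there are no other blocks. Then erase superfluous edges and vertices. A structure with $t'$ blocks of type $K_4$ now has size $O(t'+1)$.

If $t'=0$, its size is bounded. If $t'>0$ and there is no dumbbell, it is the handle structure of a triangulation with $t'$ tetrahedra. Otherwise we can push, and we start again. There are at most $t$ pushes altogether. ∎

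### 5.3 Proof of Proposition 15

We first show that $\beta(\mathcal T)\leqslant\operatorname{poly}(n)$ for every $n$-tetrahedron triangulation of $\mathbb S^3$. It suffices to find triangulations $\mathcal T_i$ with $\sum|\mathcal T_i|<n$ and $\beta(\mathcal T)\leqslant\operatorname{poly}(n)+\sum\beta(\mathcal T_i)$, since the resulting recursion has at most $n$ nodes.

*More than one vertex.* We use a form of Matveev's arch construction. Some plate $D\times I$ of $H(\mathcal T)$ joins distinct caps. Cut an adjacent theta block across into five blocks $B_1,\dots,B_5$. Let $D_1\subset D$ be a small half-disc along $B_3$, and let $D_2$ be a thin half-annulus around $D_1$ with ends along $B_2$ and $B_4$. Merge $D_1\times I$ with the two caps. Then $B_3$ meets only two strips, and becomes a plate. The union of $B_2$, $D_2\times I$ and $B_4$ is a dumbbell block. Push once, and apply Lemma 17 with $t=n-1$.

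*One vertex.* By the Rubinstein–Thompson theorem [Tho94, JR03], $\mathcal T$ contains a sphere $S_0$, other than the vertex link, that is normal or has one octagon. Among the surfaces with $\chi>0$ that use only the disc types of $S_0$, choose a coordinatewise minimal one $S$. It is connected, hence a sphere, and minimality makes it lean. Since $S_0$ omits some triangle type, $S$ is not the vertex link. So $S$ has a quadrilateral or an octagon.

Apply Theorem 10, and cut along $S$ using Lemma 16. Both resulting structures are block structures:

- The caps are the new 3-cells and the vertex handle.
- The central chunk of each triangle is a theta block.
- A tetrahedron containing only triangles has one $K_4$ block.
- A tetrahedron containing quadrilaterals has two theta blocks, and one containing octagons has two dumbbell blocks.
- Everything else lies in the $I$-bundle.

There are fewer than $n$ blocks of type $K_4$, so Lemma 17 applies.

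Now take a cell structure on a ball. Pass to a handle structure, so that the boundary is collared, and insert a product collar. By Lemma 16, the ball inside the collar can be replaced by one 3-cell at polynomial cost. Erase the collar, and coarsen the boundary to a bounded structure containing the pattern. ∎

## 6 Hierarchies

In this section we simplify the pieces of the JSJ decomposition. Surfaces are fixed once and for all unless we say otherwise.

### 6.1 Controlling the structure on a surface

A **marking** of a connected surface with boundary is a set of disjoint arcs that cuts it into a disc.

**Lemma 18.** *Let $(N,P)$ be simple. Let $\Sigma$ be an embedded face with non-empty boundary such that $\pi_1\Sigma$ is a retract of $\pi_1N$, and let $\alpha$ be a marking of $\Sigma$. For every cell structure $K$ on $(N,P)$, the structure on $\Sigma$ is equivalent, at cost $\operatorname{poly}(|K|)$, to one containing $\alpha$.*

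*Proof.* Collapse $\Sigma$ onto the wedge of circles dual to $\alpha$. The retraction extends this map over $N$. Preimages of midpoints give disjoint, connected, two-sided surfaces $F_i$ with $F_i\cap\Sigma=\alpha_i$. Among all such systems $F$, minimise $(|F\cap P|,-\chi(F))$ lexicographically.

A compression, or a boundary-compression along a face other than $\Sigma$, would lower this complexity once we discard the components missing $\Sigma$. Now consider a boundary-compressing disc meeting $\Sigma$ in an arc. This arc leaves and returns on the same side of one $\alpha_i$. Since $\alpha$ cuts $\Sigma$ into a disc, the arc is parallel into $\alpha_i$. As $F$ is incompressible, the boundary-compression cuts off a clean disc. Finally, each $F_i$ meets $P$ and has homologically non-trivial boundary. So $F$ is essential.

By Lemma 5(b) and Theorem 10, $K$ is equivalent at polynomial cost to a structure containing $F$. Restrict this equivalence to $\Sigma$. ∎

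A surface in the interior of $N$ need not give a simple pair when we cut along it. It does so in a suitable finite cover.

**Lemma 19.** *Let $S$ be a connected essential surface with non-empty boundary in $(N,P)$, and let $\alpha$ be a marking of $S$. Suppose that one of the following holds:*

(i) *$N$ is as in Theorem 6(a), and all faces are discs;*

(ii) *$N$ is finite-volume hyperbolic, $P$ is empty, and $S$ is geometrically finite with no accidental parabolics.*

*If $S$ is a subcomplex of $K$, then its structure is equivalent, at cost $\operatorname{poly}(|K|)$, to one containing $\alpha$.*

*Proof.* By Theorem 6, there is a fixed finite cover $\tilde N$ in which $S$ lifts homeomorphically and $\pi_1S$ is a retract. Lift $K$ and $P$, and cut along this one lift of $S$. We get a pair $(N^*,P^*)$ with new faces $S_\pm$. By Lemma 18, applied to $S_+$, it suffices to show that this pair is simple.

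It is irreducible, with incompressible faces. In case (i) it has no incompressible torus. In case (ii), such a torus is parallel in $\tilde N$ to a boundary component. The product region cannot contain $S$, so this component is clean.

Let $A$ be an incompressible clean annulus with core $\gamma$. In case (ii), suppose first that $\gamma$ is parabolic. Then any end of $A$ on $S_\pm$ is peripheral, and we can slide it across $\partial S_\pm$. The resulting annulus is boundary-parallel in $\tilde N$, through a solid torus that cannot contain $S$. So $A$ is inessential.

In all other cases, both ends of $A$ lie on $S_\pm$, and $\gamma$ has cyclic centraliser. The retraction shows that the two ends are homotopic in $S$. If they lay on opposite sides of $S$, we would get an element commuting with $\gamma$ and having intersection number $\pm1$ with $S$. This is impossible, since $\gamma$ has intersection number zero.

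So the ends cobound an annulus in $S_+$, say. Its union with $A$ is a compressible torus that does not lie in a ball, and so bounds a solid torus. The curve $\gamma$ is not a proper power in $\pi_1S$, and hence, by the retraction, not in $\pi_1\tilde N$. So $\gamma$ is a longitude, and $A$ is inessential. ∎

### 6.2 Manifolds without incompressible tori

**Proposition 20.** *Let $N$ be irreducible, with non-empty boundary and no incompressible torus. If all faces of $P$ are discs, then $(N,P)$ is simplifiable.*

*Proof.* Let $h(N)$ be the largest number of disjoint, non-parallel, closed incompressible surfaces in $N$. We induct on $(h(N),-\chi(N))$. Balls are covered by Proposition 15.

If $\partial N$ is compressible, let $S$ be a compressing disc meeting $P$ as few times as possible. Cutting along $S$ does not increase $h$, and lowers $-\chi$ for each component.

Otherwise, let $S$ be a connected non-separating surface with non-empty boundary that is incompressible and boundary-incompressible. Isotope it to meet $P$ minimally. Cutting along $S$ lowers $h$, since a boundary component meeting $S$ can be added to any family of surfaces in the cut manifold.

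In both cases $S$ is essential, and $(N,P)$ is simple. Use Theorem 10 to make $S$ a collared subcomplex. If $S$ is not a disc, use Lemmas 19 and 8(a) to make a fixed marking $\alpha$ of $S$ a subcomplex too. Cut along $S$, and add both copies of $\alpha$ to the pattern. This gives a fixed pair, all of whose faces are discs, and it is simplifiable by induction. By Lemma 8(b), we are left with a bounded structure and a layered product over $S$ in which every layer contains $\alpha$. Lemma 9(b) finishes the proof. ∎

### 6.3 Hyperbolic pieces

**Proposition 21.** *A finite-volume hyperbolic manifold $X$ with non-empty boundary is simplifiable.*

*Proof.* Choose a class in $H_2(X,\partial X)$ whose boundary is non-zero on every torus. Represent it by a norm-minimising surface $S$ whose components have negative Euler characteristic, with as many boundary curves as possible.

An accidental parabolic would give an embedded annulus from a non-peripheral curve of $S$ to $\partial X$, with interior disjoint from $S$ [CL99, Lemma 2.1]. Surgery along it would preserve the class and the Euler characteristic, and add two boundary curves. So there are no accidental parabolics. Discard closed components and parallel copies. Then $S$ is essential, its components are non-separating, and it meets every boundary torus. Hence $X$ cut along $S$ contains no incompressible torus.

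Make $S$ a collared subcomplex by Theorem 10. We claim that a fixed marking $\alpha$ of each component can also be made a subcomplex at polynomial cost. If no component is a fibre, this follows from Lemmas 19 and 8(a).

Otherwise $S$ is a single fibre, with pseudo-Anosov monodromy $\varphi$. By coarsening to a spine and using finiteness, we may assume that the structure on $S$ is $g(\alpha)$ for some mapping class $g$. Cut along $S$, and put $g(\alpha)$ into the pattern on $S\times\{0\}$ only. This pair is simple, and its homeomorphism type does not depend on $g$. Lemma 18, applied to $S\times\{1\}$, shows that $g(\alpha)$ and $\varphi g(\alpha)$ are equivalent at polynomial cost.

By Lemma 9(a), $g^{-1}\varphi g$ has polynomial word length. By Section 2.3, $g=\varphi^kw$ for some $k$ and some word $w$ of polynomial length. So we can change the structure on $S$ to $\varphi^k(\alpha)$. An isotopy of $X$ around the fibration turns this into $\alpha$, which proves the claim.

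Now cut along $S$, and add both copies of the markings to the pattern. The faces that are not discs are annuli in $\partial X$. Let $f$ be one of them. By Theorem 6(b), there is a finite cover $\tilde X$ in which $f$ lifts homeomorphically and $\pi_1f$ is a retract. Cut $\tilde X$ along the whole preimage of $S$, and lift the pattern. This pair is simple: an incompressible clean annulus is boundary-parallel in $\tilde X$, through a solid torus that misses the preimage of $S$.

By Lemmas 18 and 8(a), a fixed spanning arc of $f$ can be made a subcomplex. Do this for each $f$, and add the arcs to the pattern. All faces are now discs, so Proposition 20 applies. Finish with Lemmas 8(b) and 9(b). ∎

### 6.4 Seifert fibred pieces

**Proposition 22.** *Let $X$ be Seifert fibred with non-empty boundary, and let $P$ be a (possibly empty) union of fibres. Then $(X,P)$ is simplifiable.*

*Proof.* Suppose first that $X$ is a solid torus. If $P$ is empty, some meridian disc is a vertex surface [JT95], and hence lean. Otherwise $(X,P)$ is simple, and a meridian disc meeting $P$ minimally has a lean representative. In both cases apply Theorem 10, Proposition 15, and Lemmas 8(b) and 9(b).

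In general, we induct on minus the Euler characteristic of the base orbifold. In the given triangulation, let $A$ have least weight among all clean incompressible annuli that are not boundary-parallel. We claim that $A$ is lean.

If not, write $A=A'+2Y$ and apply Theorem 4. All components of the summands have $\chi=0$. None is an annulus: since $P$ consists of fibres, such an annulus could not be boundary-parallel, and it would be lighter than $A$. So $2Y$ is closed, and $A'$ contains two Möbius bands. The frontier of the lighter one is incompressible, is lighter than $A$, and is not boundary-parallel because $X$ is not a solid torus. This is a contradiction.

The annulus $A$ is vertical in a fibration for which $P$ is still a union of fibres. Cutting along $A$ therefore gives one of finitely many pairs, to whose components the induction applies. Use Theorem 10, Lemma 8(b) and the annulus case of Lemma 9(b). ∎

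## 7 Gluing along tori

We now assemble the pieces. Call a piece **twisting** if some finite-index subgroup of its mapping class group acts on each boundary torus by powers of a single Dehn twist. The action may be trivial. Hyperbolic pieces are twisting, and so are Seifert fibred pieces other than $T^2\times I$. So is a solid torus with its core marked.

**Lemma 23.** *Let $M$ be a fixed union of twisting pieces glued along tori. Suppose that these tori are collared subcomplexes of $K$, and that the structure on each piece can be reduced to bounded size at polynomial cost. Then so can $K$.*

*Proof.* By Lemma 8(b), we reach bounded structures on the pieces, joined by layered products of polynomial size. Let $G$ be the product of the finite-index subgroups. The structure on the pieces is $g(C)$, where $g\in G$ and $C$ comes from a finite list.

On the two sides of a torus, $g$ acts by powers $\tau_+^{k_+}$ and $\tau_-^{k_-}$ of twists. By Lemma 9(a), $\tau_+^{-k_+}\tau_-^{k_-}$ has polynomial word length in the virtually free group $GL_2(\mathbb Z)$. If the two twists have different slopes, then $k_+$ and $k_-$ are both polynomially bounded. If they have the same slope, then $k_+-k_-$ is polynomially bounded.

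These quantities, over all the tori, define a homomorphism from $G$ to a free abelian group of finite rank. Subgroups of such a group are undistorted. So some word $g'$ of polynomial length, in finitely many fixed elements of $G$, has the same image as $g$. By finiteness, $g(C)$ is equivalent to $gg'^{-1}(C)$ at polynomial cost. After this change, each layered product satisfies the torus case of Lemma 9(b). ∎

*Proof of Theorem 2.* If $M$ is Seifert fibred or hyperbolic, then it has non-empty boundary, and Propositions 21 and 22 apply.

Otherwise, take a least-weight essential torus in a simplicial subdivision of the given triangulation. It is lean, since by Theorem 4 a summand $2Y$ would contain a lighter essential torus. Make it a collared subcomplex and repeat in the cut manifold, using Lemma 8(b). After boundedly many rounds, we have a maximal family of disjoint non-parallel essential tori. This family contains the JSJ tori up to isotopy.

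As $M$ is not a closed geometric manifold, each JSJ piece is hyperbolic, or Seifert fibred and not $T^2\times I$. Propositions 21 and 22 and Lemma 23 show that $M$ is simplifiable. ∎

*Proof of Theorem 1.* Pass to $H(\mathcal T)$. The handles along $\ell$ form a solid torus $V$ with core $\ell$. To keep $\ell$ as a subcomplex, add an annulus of $\mathcal T''$ that runs from $\ell$ to $\partial V$. Cut along this annulus, each handle of $V$ is a cone on a disc, so $\mathcal T''$ is still a shelled subdivision. The torus $\partial V$ is collared in $V$. Erasing all but one meridian disc and coarsening the boundary reduces $(V,\ell)$ to bounded size.

The knot exterior is irreducible and is not $T^2\times I$. Make its JSJ tori into collared subcomplexes as above, and apply Lemma 23 to its JSJ pieces together with $(V,\ell)$. We reach a structure of bounded size on the pair. Lemma 7 converts the equivalence into polynomially many edge-ideal moves, and finiteness connects the finitely many possible outcomes. ∎

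## 8 Dependence on the manifold

The polynomials in Sections 4 and 5 are universal. Dependence on the manifold enters later, through the lengths of the hierarchies, the genera of their surfaces and the degrees of the covers. Theorem 10 cannot remove this dependence, because an essential surface in an $n$-tetrahedron triangulation can have genus exponential in $n$.

**Question 24.** Can the polynomials in Theorems 1 and 2 be chosen independently of $K$ and $M$?
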